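\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Mb}{\overline{\mathcal M_g^n}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\bk}{\mathbf k}
\newcommand{\bN}{\mathbf N}

\begin{document}

\title[Uniformizable compactifications]{Uniformizable compactifications of moduli of curves and Bogomolov--Katzarkov surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The compactification of the moduli stack of pointed curves with ramification index $p$ along the boundary is shown to be uniformizable for every $p\ge5$, and this bound is optimal. Up to a fixed factor, the indices may also be prescribed independently on the boundary components. We prove that Bogomolov--Katzarkov surfaces of exponent $N\notin\{1,2,3,4,6\}$ have holomorphically convex universal coverings, and that this fails for $N=2$.
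\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements}

Let $\Sigma=\Sigma_g^n$ be the oriented surface of genus $g$ with $n$ punctures, where $2g-2+n>0$, and let $\PMod(\Sigma)$ be its pure mapping class group. A \emph{weight} $\bk$ assigns a positive integer $k_c$ to each essential simple closed curve $c$, depending only on the $\PMod(\Sigma)$-orbit of $c$. These orbits index the boundary divisors of the moduli stack $\Mb$ of stable curves. Taking roots of order $k_c$ along the local branches of the boundary, Eyssidieux and Funar \cite{EF} obtained a smooth proper Deligne--Mumford stack $\Mb[\bk]$ with
\[
\pi_1(\Mb[\bk])=\PMod(\Sigma)/\langle T_c^{k_c}\rangle ,
\]
where $T_c$ is the Dehn twist about $c$. Such a stack is \emph{developable} if its isotropy groups inject into its fundamental group. It is \emph{uniformizable} if they inject into a finite quotient of that group, that is, if some finite \'etale covering is a smooth projective variety.

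According to \cite[Theorem 1.1]{EF}, the stack is uniformizable for constant odd weights $p\ge5$, and for a sequence of weights taking the value $2p$ on nonseparating curves and $p/\gcd(p,4)$ on separating ones, with $p$ even. The corresponding groups are therefore K\"ahler. This last conclusion is now known for all weights, by general results on stacks with projective moduli space \cite{HW,JL}. Those results say nothing about uniformizability. Particular weights are provided by the level structures of \cite{Lo,PJ,BP,Bo}, and the problem of deciding which weights occur is raised in \cite{EF}.

Our first result settles the constant weights and shows that all ratios between the $k_c$ are possible.

\begin{theorem}\label{unif}
Let $2g-2+n>0$.
\begin{enumerate}
\item The stack $\Mb[p]$ is uniformizable for every $p\ge5$. If $g\ge1$ and $(g,n)\ne(1,1)$, it is not even developable for $p\le4$.
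\item There is an integer $d=d(g,n)\ge1$ such that $\Mb[d\bk]$ is uniformizable for every weight $\bk$.
\end{enumerate}
\end{theorem}

The first part uses a finite affine group, which Coulon, Sisto and Wilton \cite{CSW} employed to compute the orders of simple loops. The second rests on a mapping class group invariant form, for simple curves, of the omnipotence theorem of Wise and Bajpai (Proposition \ref{omni}). Whether such a form exists is asked in the concluding remarks of \cite{EF}. Its proof adapts the $p$-group construction of Malestein and Putman \cite{MP}, which was extended to closed surfaces by Klukowski \cite{Kl}.

These stacks were introduced in order to study the surfaces of Bogomolov and Katzarkov \cite{BK}. By a \emph{nodal fibration} we mean a non-isotrivial fibration $f:S\to C$ of a smooth projective surface, with connected fibers of genus $g\ge2$ which are reduced and at worst nodal. Let $B$ be the set of critical values and choose positive integers $\bN=(N_b)_{b\in B}$. Give multiplicity $N_b$ to the branches of $f^{-1}(b)$, and let $\widetilde S[\bN]$ be the normal surface underlying the universal covering of the resulting orbifold. When all $N_b$ equal $N$, it is the universal covering of the Bogomolov--Katzarkov surface of exponent $N$ (see Section \ref{setting}). By \cite[Theorem 1.2]{EF} it is then holomorphically convex for $N\notin\{1,2,3,4,6,8,12,16,20,24\}$. The Stein property proved in \cite{EF2} for the stacks themselves gives no further exponent.

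\begin{theorem}\label{convex}
Let $f$ be a nodal fibration and let $N$ be a common divisor of the $N_b$. If $N\notin\{1,2,3,4,6\}$, then $\widetilde S[\bN]$ is holomorphically convex, and it is Stein when the fibers of $f$ are stable. If all fibers are of compact type, the same holds for every $N\ge4$.
\end{theorem}

As in \cite{EF}, we apply the linear Shafarevich theorem \cite{EKPR} to the quantum representations of surface groups considered by Koberda and Santharoubane \cite{KS}. The gain comes from the level $2N$. There simple loops have order dividing $N$, although Dehn twists can have order $4N$, and the discrepancy disappears when mapping classes act by conjugation.

One would like to remove the restriction on $N$ altogether. This is impossible. For $N=1$ it follows at once from the recent counterexample to the Shafarevich conjecture \cite{OAI}. We show that this counterexample can be made to survive ramification.

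\begin{theorem}\label{counter}
\begin{enumerate}
\item There is a nodal fibration with stable fibers for which $\widetilde S[\bN]$ is not holomorphically convex whenever $\gcd_b N_b\le2$. In particular, the Shafarevich conjecture fails for a Bogomolov--Katzarkov surface of exponent $2$.
\item There is a nodal fibration with stable fibers for which $\widetilde S[3]$ is not Stein.
\end{enumerate}
\end{theorem}

Thus the common divisor in Theorem \ref{convex} cannot be replaced by any lower bound on the $N_b$. We do not decide holomorphic convexity for $N=3,4,6$ in general, nor the Stein property for $N=4,6$.

Section 2 deals with constant weights and Section 3 with arbitrary ones. In Section 4 we construct the linear representations which are used in Section 5 to prove Theorem \ref{convex}. Section 6 proves Theorem \ref{counter}. We work over $\C$ throughout.

\section{The orbifold $\Mb[p]$ and its isotropy groups}

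\subsection{Conventions}
Put $\Pi=\pi_1(\Sigma)$. In Sections 2--4, a \emph{curve} is a simple closed curve which is neither null-homotopic nor peripheral. Its \emph{type} is its $\PMod(\Sigma)$-orbit. We use the same words for elements of $\Pi$ representing it. A \emph{multitwist} is a product $\prod T_c^{m_c}$ over disjoint nonisotopic curves. It determines the curves with $m_c\neq0$ and their exponents. A mapping class is \emph{pseudo-periodic} if some positive power of it is a multitwist, possibly trivial.

\begin{lem}\label{criterion}
Suppose that a homomorphism from $\PMod(\Sigma)$ to a finite group kills all $T_c^{k_c}$, and that each pseudo-periodic element of its kernel is a multitwist $\prod T_c^{m_c}$ with $k_c\mid m_c$. Then $\Mb[\bk]$ is uniformizable.
\end{lem}

\begin{proof}
Consider a stable curve obtained by pinching a multicurve $\alpha$. The local fundamental group of $\mathcal M_g^n$ at this point is a subgroup of $\PMod(\Sigma)$ in which the twists about the curves of $\alpha$ generate a subgroup of finite index. The isotropy group of $\Mb[\bk]$ is its quotient by the $T_c^{k_c}$, $c\in\alpha$; see \cite[Section 4.2]{EF}. The hypothesis makes this quotient inject.
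\end{proof}

\subsection{A finite affine group}
Let $p\ge5$ and $\zeta=e^{2\pi i/p}$. Set
\[
\Phi_p=(\Z[\zeta]/p\Z[\zeta])\rtimes\langle\zeta\rangle .
\]
This group has exponent $p$, because $\sum_{i=0}^{p-1}\zeta^{ij}$ is $0$ or $p$. Let $s$ be the rotation $\zeta$, let $t$ be the translation by $1$, and let $\tau=[s,t]$ be the translation by $\zeta-1$.

The element $(\zeta-1)^2$ is a primitive vector of the lattice $\Z[\zeta]$. Indeed it is a unit for $p=6$, and for the other values of $p$ the elements $1,\zeta,\zeta^2$ belong to a basis. Hence $\tau$ has order $p$ and
\begin{equation}\label{comm}
[s,\tau^m]=1\quad\Longleftrightarrow\quad p\mid m .
\end{equation}

Call a connected surface with boundary \emph{large} if it has positive genus or a puncture. A surface of negative Euler characteristic with at most two boundary circles is large. Since $\tau^{\pm1}=[s,t^{\pm1}]$, the standard presentation of the fundamental group gives:

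\smallskip
\noindent$(*)$ \emph{A large surface carries a flat $\Phi_p$-bundle with monodromy $\tau$ along a given oriented boundary circle and trivial monodromy along the other boundary circles.}
\smallskip

Let $\Pi(p)$ be the intersection of the kernels of all homomorphisms $\Pi\to\Phi_p$. It is characteristic of finite index, and $\Pi/\Pi(p)$ has exponent $p$. Every curve has order exactly $p$ in $\Pi/\Pi(p)$. For nonseparating curves this is seen in homology, and for separating ones we apply $(*)$ to both sides.

\subsection{Detecting multitwists}

\begin{prop}\label{detect}
Let $p\ge5$ and let $f$ be a pseudo-periodic mapping class of $\Sigma$, not assumed to fix the punctures. If $f$ is trivial in $\Out(\Pi/\Pi(p))$, then $f$ is a multitwist whose exponents are divisible by $p$.
\end{prop}

\begin{proof}
The class $f$ acts trivially on $H_1(\Sigma;\Z/p)$. By Ivanov's theorem \cite[Corollary 1.8]{Iv}, it preserves each piece of a decomposition along some multicurve and is trivial or pseudo-Anosov on each piece. Being pseudo-periodic, it is a multitwist.

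The twist $T_c^p$ changes a loop by inserting conjugates of $c^{\pm p}$, so it acts trivially on $\Pi/\Pi(p)$. Arguing by contradiction, we may thus assume that $f=\prod_{c\in\alpha}T_c^{m_c}$, where $\alpha\ne\emptyset$ and no $m_c$ is divisible by $p$. It is enough to find $\phi:\Pi\to\Phi_p$ and a loop $x$ with
\[
\phi(x)=1,\qquad \phi(f(x))\neq1 .
\]
Let $\mathcal G$ be the dual graph of $\alpha$. Its vertices are the pieces of $\Sigma\setminus\alpha$, which have negative Euler characteristic. For a set $U$ of vertices, the \emph{cut} $\partial U$ is the set of edges with exactly one end in $U$.

\smallskip
\emph{Case 1: $\mathcal G$ is not a tree.} Take an embedded cycle with edges $c_1,\dots,c_l$, and a loop $x$ which follows it and crosses each $c_i$ once. If
\begin{equation}\label{want}
\phi(x)=\phi(c_2)=\dots=\phi(c_l)=1\quad\text{and}\quad \phi(c_1)\text{ has order }p,
\end{equation}
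then $\phi(f(x))$ is conjugate to $\phi(c_1)^{\pm m_{c_1}}\ne1$. Let $Z,Z'$ be the components of $\Sigma\setminus(c_1\cup\dots\cup c_l)$ on the two sides of $c_1$.

Suppose that $Z=Z'$ for some choice of the cycle and of $c_1$. Then there is a loop $y$ crossing $c_1$ once and missing the other $c_i$. After twisting it about $c_1$, its algebraic intersection number with $x$ is zero. The homomorphism $\phi(\gamma)=s^{\langle y,\gamma\rangle}$ satisfies \eqref{want}.

Suppose now that $Z\ne Z'$ for every choice. Then $l\ge2$, and the ends of an edge $e$ are never joined by two edge-disjoint paths avoiding $e$. By Menger's theorem, every edge lies in a cut of size at most two.

We claim that $Z$ is large. Let $Y\subset Z$ be the piece adjacent to $c_1$. If its only boundary curves are the two on the cycle, then $Y$ is large. Otherwise let $e$ be another one, and take a cut of size at most two containing $e$. The cycle meets this cut in an even number of edges, hence in none. The side of the cut opposite to the cycle thus gives a subsurface of $Z$ with at most two boundary circles, and this subsurface is large. The same argument applies to $Z'$.

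Use $(*)$ on $Z$ and $Z'$, with monodromy $\tau$ along $c_1$. Take trivial bundles on the other components, and glue. The monodromy along $c_2$ is trivial, so the gluing along $c_2$ is arbitrary. As $x$ crosses $c_2$ once, we can choose it so that $\phi(x)=1$. This gives \eqref{want}.

\smallskip
\emph{Case 2: $\mathcal G$ is a tree.} A leaf $Y$ has positive genus or at least two punctures. Let $a\in\pi_1(Y)$ be a standard generator on a handle in the first case, and around a puncture in the second. For each $\epsilon\in\{0,1,-1\}$ there is a homomorphism $\pi_1(Y)\to\Phi_p$ sending $a$ to $s$ and the boundary to $\tau^\epsilon$.

Take two leaves $Y,Y'$ with such elements $a,a'$. Let $c_1,\dots,c_l$ be the path from $Y$ to $Y'$, and use it to base both loops on $c_1$. There is a homomorphism $\phi$ with
\[
\phi(a)=\phi(a')=s,\qquad \phi(c_1)=\tau,\qquad \phi(c_i)=1\quad(i\ge2).
\]
For $l=1$ this is immediate. For $l\ge2$, apply $(*)$ to the subsurface between $c_1$ and $c_2$, take $\epsilon=0$ on $Y'$, and adjust the gluing along $c_2$ to obtain $\phi(a')=s$. The loop $x=aa'^{-1}$ satisfies $\phi(x)=1$, whereas $\phi(f(x))$ is conjugate to $[s,\tau^{\pm m_{c_1}}]$. This is nontrivial by \eqref{comm}.
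\end{proof}

\subsection{Proof of Theorem \ref{unif}(1)}
For $p\ge5$, apply Lemma \ref{criterion} and Proposition \ref{detect} to $\PMod(\Sigma)\to\Out(\Pi/\Pi(p))$.

If $g\ge1$ and $(g,n)\ne(1,1)$, some curve $z$ bounds a one-holed torus. Let $a,b$ be curves in this torus meeting once. The class $\iota=(T_aT_b)^3$ induces the involution of an elliptic tail, and $\iota^2=T_z$. It therefore defines an isotropy element of order $2p$ in $\Mb[p]$.

For $p=1,2,3,4$, the quotient of the braid group $B_3$ by the relation $\sigma_1^p=1$ has order $1,6,24,96$ respectively \cite{Co}. Its quotient by the central element $(\sigma_1\sigma_2)^3$ is the $(2,3,p)$ triangle group, of order $1,6,12,24$. So the order of $\iota$ in $\pi_1(\Mb[p])$ is at most $1,1,2,4$ respectively, which is less than $2p$. \qed

\section{Level structures with arbitrary weights}

\subsection{Passing to a finite covering}
A normal subgroup $K$ of $\Pi$ is called \emph{invariant} if it is preserved by $\PMod(\Sigma)$. We write $\Sigma_K$ for the associated covering. The next lemma follows the pattern of the level structures of \cite{Lo,Bo}.

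\begin{lem}\label{cover}
Let $K$ be invariant of finite index, and let $o_c$ be the order of the curve $c$ in $\Pi/K$. For $p\ge5$, the stack with weight $(p\,o_c)_c$ is uniformizable.
\end{lem}

\begin{proof}
We apply Lemma \ref{criterion} to $\PMod(\Sigma)\to\Out(\Pi/K(p))$. This map kills $T_c^{po_c}$, since $c^{po_c}\in K(p)$.

Let $f$ be a pseudo-periodic element of the kernel. Represent it by an automorphism $\varphi$ of $\Pi$ which is the identity modulo $K(p)$. Then $\varphi|_K$ represents a lift $\tilde f$ of $f$ to $\Sigma_K$. For sufficiently divisible $M$ we have
\[
f^M=\prod_c T_c^{n_c},\qquad \tilde f^M=\prod_c\prod_{\tilde c}T_{\tilde c}^{\,n_c/o_c},
\]
where $\tilde c$ runs over the components of the preimage of $c$. By Proposition \ref{detect} applied to $\Sigma_K$, the class $\tilde f$ is a multitwist and $n_c/(Mo_c)\in p\Z$.

Thus $\tilde f$ is also a lift of $f'=\prod T_c^{n_c/M}$, and $f'$ is represented by an automorphism which agrees with $\varphi$ on $K$. Roots in $\Pi$ are unique, so the two automorphisms coincide and $f=f'$.
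\end{proof}

\subsection{Homology classes of lifted curves}

\begin{lem}\label{lifts}
Let $G=\Pi/K$ be finite and let $c$ be a curve. Assume that, on each side of $c$, the group $\langle c\rangle$ has index at least $3$ in the image in $G$ of the fundamental group of the adjacent component of $\Sigma\setminus c$. Then the components of the preimage of $c$ are nonseparating and have pairwise distinct classes in $H_1(\Sigma_K;\F_2)$.
\end{lem}

\begin{proof}
The dual graph of the preimage is connected and edge-transitive, and its valences are at least $3$. We must exclude cuts of size one or two. If one edge were a bridge, all would be, and the graph would have a leaf.

Suppose that $U$ is a minimal set with $|\partial U|=2$. Some edge has both ends in $U$, and by transitivity it lies in a cut $\partial U'$ of size two. Then $U\cap U'$ is a nonempty proper subset of $U$, so $|\partial(U\cap U')|\ge3$. Since there is no bridge, the inequality
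\[
|\partial(U\cap U')|+|\partial(U\cup U')|\le|\partial U|+|\partial U'|=4
\]
shows that $U\cup U'$ contains every vertex. The same holds with $U'$ replaced by its complement. Hence $U$ contains every vertex, which is absurd.
\end{proof}

Let $G_0=\Pi/K_0$ be the largest quotient of $\Pi$ of exponent $3$ and nilpotency class at most $2$. Put $H=H_1(K_0;\F_2)$. The covering has degree at least $9$, so $\dim H\ge10$.

\begin{lem}\label{types}
Let $c,\gamma\in\Pi$ be curves. Then $[c^3]\in H$ is the class of a nonseparating curve of $\Sigma_{K_0}$. If $[\gamma^3]=[c^3]$, then $\gamma$ and $c$ have the same type.
\end{lem}

\begin{proof}
We first check that $\langle c\rangle\subset G_0$ is nontrivial and determines the type of $c$. Nonseparating curves are those with nonzero image in $H_1(\Sigma_g;\F_3)$. Let $c$ be separating.

If $n\ge1$, its type is given by the genus $h$ and the set of punctures $I$ of the side not containing the last puncture. The homology class of $c$ determines $I$. After filling in the first $n-1$ punctures, $c$ gives an element of rank $2h$ in $\Lambda^2H_1(\Sigma_g;\F_3)$.

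If $n=0$, the curve gives a bivector modulo the symplectic form. Its three representatives have ranks $2h$, $2g-2h$ and $2g$, where $h$ is the genus of one side. This again determines the type.

Next, each component $Y$ of $\Sigma\setminus c$ has noncyclic image in $G_0$. This is visible in homology if $Y$ has positive genus, or if $Y$ has two punctures and $n\ge3$. Otherwise $\pi_1(Y)$ contains both a loop which is nonzero in homology and the boundary of an unpunctured subsurface of positive genus. The latter is null-homologous and nontrivial in $G_0$.

Lemma \ref{lifts} therefore applies, and gives the first assertion. If $[\gamma^3]=[c^3]$, the deck transformation $\gamma$ fixes the class of the lift $c^3$, and hence preserves this lift. So $\gamma\in\langle c\rangle$ in $G_0$, and the types agree.
\end{proof}

\subsection{Isolating one type}

\begin{lem}\label{isolate}
For every curve $c\in\Pi$ there are a subgroup $K_c\subset\Pi$ of finite index and a homomorphism $\eta$ from $K_c$ to a free abelian group with the following properties: $\eta$ is nonzero on $\langle c\rangle\cap K_c$, and it vanishes on $\langle\gamma\rangle\cap K_c$ for every curve $\gamma\in\Pi$ of another type.
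\end{lem}

\begin{proof}
Put $y=c^3$. Let $I$ be the augmentation ideal of $\F_2[K_0]$. For $n>0$ the graded algebra $\bigoplus I^m/I^{m+1}$ is the tensor algebra of $H$. For $n=0$ it is the quotient of that algebra by the single relation $\sum(a_i\otimes b_i+b_i\otimes a_i)$, where $a_i,b_i$ is a symplectic basis \cite{La}. In both cases, linear forms $\lambda_1,\dots,\lambda_m$ on $H$ with $\lambda_i\cup\lambda_{i+1}=0$ define a linear form on $I^m/I^{m+1}$. Its value on $(x-1)^m$, for $x\in K_0$, is $\prod_i\lambda_i(x)$.

Fix $u\in H\setminus\{0\}$. Consider the graph whose vertices are the forms with $\lambda(u)=1$, two of them being adjacent when their cup product vanishes. It has a loop at each vertex, and it is connected. This is clear for $n>0$. For $n=0$, two vertices $\lambda,\mu$ have a common neighbor unless $\lambda+\mu$ is Poincar\'e dual to $u$, and in that case we pass through any third vertex.

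If $m$ is a large power of $2$, there is thus for each $u$ a walk $\lambda_1,\dots,\lambda_m$ visiting all vertices. The product $\prod\lambda_i$ is the characteristic function of $u$. Summing over $u\notin\{0,[y]\}$, we obtain a linear form $\psi$ on $I^m/I^{m+1}$ with
\[
\psi\big((x-1)^m\big)=1\quad\Longleftrightarrow\quad [x]\notin\{0,[y]\}.
\]

Let $J\subset I^m$ be the ideal with $J/I^{m+1}=\ker\psi$. Let $G=K_0/K_c$ be the image of $K_0$ in the finite ring $\F_2[K_0]/J$, and let $z$ be the nontrivial element of $1+I^m/J$. It is a central involution. Since $x^m=1+(x-1)^m$, in $G$ we have
\[
y^m=1,\qquad x^m=z\quad\text{whenever }[x]\notin\{0,[y]\}.
\]
Moreover $z\notin\langle y\rangle$. Otherwise $z=y^{q}$ for a power of two $q<m$, and $(y-1)^q\in I^m$. This is impossible, because $\lambda^{\otimes q}$ is nonzero on $(y-1)^q$ when $\lambda(y)=1$.

Define $\eta:K_c\to H_1(K_c;\Z)$ by $\eta(x)=[x]-z\cdot[x]$. If $\gamma$ is a curve of another type, Lemma \ref{types} gives $z=\gamma^{3m}$ in $G$. So $z$ fixes the class of every power of $\gamma$ lying in $K_c$, and $\eta$ kills that power.

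Finally, the complement of the nonseparating curve $y$ in $\Sigma_{K_0}$ carries a hyperplane of $H$, and $G$ surjects onto $H$. Hence Lemma \ref{lifts} applies to $y$ and the covering $\Sigma_{K_c}\to\Sigma_{K_0}$. As $z\notin\langle y\rangle$, the involution $z$ moves the lift of $y$, and so it changes its homology class.
\end{proof}

\begin{prop}\label{omni}
There is an integer $d_0\ge1$ such that, for every weight $\bk$, some invariant subgroup $K$ of finite index satisfies $o_c=d_0k_c$ for all curves $c$.
\end{prop}

\begin{proof}
Choose one curve of each type, and a characteristic subgroup $K_1$ of finite index contained in the corresponding groups $K_c$. Let $d_0\ge5$ be a multiple of the exponent of $\Pi/K_1$.

For a type $\theta$, let $\Lambda_\theta$ be the largest torsion-free quotient of $H_1(K_1;\Z)$ which kills $[\gamma^{d_0}]$ for all curves $\gamma\in\Pi$ of the other types. All automorphisms of $\Pi$ representing pure mapping classes act on $\Lambda_\theta$. They permute the elements of type $\theta$ transitively up to inversion. By Lemma \ref{isolate}, the vectors $[c^{d_0}]$ with $c$ of type $\theta$ are therefore all nonzero, and they have the same divisibility $e_\theta$. Set
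\[
K=\Pi(d_0)\cap\bigcap_\theta\ker\big(K_1\to\Lambda_\theta/e_\theta k_\theta\Lambda_\theta\big).
\]
This subgroup is invariant of finite index. A power $c^j$ of a curve lies in $\Pi(d_0)$ exactly when $d_0\mid j$. It then lies in the other groups exactly when $k_c$ divides $j/d_0$.
\end{proof}

\subsection{End of proof of Theorem \ref{unif}}
Proposition \ref{omni} and Lemma \ref{cover} give the second assertion, with $d=5d_0$. \qed

\section{Quantum representations of surface groups}

\subsection{The skein TQFT}
From now on $\Sigma=\Sigma_g$ is closed and $g\ge2$. We identify $\Mod(\Sigma_g^1)$ with $\Aut^+(\Pi)$, and $\Pi$ with the point-pushing subgroup.

Let $r\ge5$ with $r\ne6$. There is a primitive $r$-th root of unity $\xi=e^{2\pi ij/r}$ with negative real part: take $j=(r-1)/2$ for odd $r$, $j=r/2-1$ if $4\mid r$, and $j=r/2-2$ otherwise. Choose a primitive $4r$-th root of unity $A$ with $A^4=\xi$. We use the following properties of the TQFT $V_{2r}$ of \cite{BHMV}.

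The colors are $0,\dots,r-2$. The space of a sphere with three colored points is a line if the colors satisfy the triangle inequalities and have even sum at most $2r-4$. Otherwise it is zero. Cutting a surface along disjoint curves decomposes its space into a sum, over the colorings of these curves, of tensor products of the spaces of the pieces. This decomposition is compatible with mapping classes supported in the pieces. A twist acts on the summands where its curve has color $i$ by
\[
\mu_i=(-1)^iA^{i(i+2)} .
\]
An unknot of color $2$ has value $\delta=\xi+1+\xi^{-1}$. Our choice of $\xi$ gives $0<|\delta|<1$.

Let $W$ be the space of $\Sigma_g$ with one point of color $2$, and let $\rho:\Mod(\Sigma_g^1)\to PGL(W)$ be the resulting representation.

\subsection{Orders and infiniteness}

\begin{lem}\label{order}
Every curve $x\in\Pi$ satisfies $\rho(x)^r=1$. If $r$ is even and $c$ is a separating curve of $\Sigma_g^1$, then $\rho(T_c)^{r/2}=1$.
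\end{lem}

\begin{proof}
Up to conjugacy, $x=T_{x^+}T_{x^-}^{-1}$, where $x^\pm$ bound an annulus containing the marked point. Their colors are equal or differ by $2$, and $\mu_{i+2}/\mu_i=\xi^{i+2}$. A separating curve has even color, and $\mu_{2j}=\xi^{j(j+1)}$.
\end{proof}

\begin{lem}\label{pants}
If $P\subset\Sigma_g$ is a $\pi_1$-injective pair of pants, then $\rho(\pi_1(P))$ is infinite.
\end{lem}

\begin{proof}
Put the marked point in $P$ and color $\partial P$ by $2$. The complement of $P$ has nonzero space, since all curves of a pants decomposition can be colored by $2$. It thus suffices to consider the projective action on the space $W_0$ of a sphere with four points of color $2$.

Up to scalars and inversion, two generators of $\pi_1(P)$ act on $W_0$ as the twists $X$ and $Y$ about curves enclosing the points $1,2$ and the points $2,3$. The eigenvalues of these twists are $1,\xi^2,\xi^6$, the last being absent for $r=5$. Since $r\nmid6$, the eigenvalue $1$ is simple.

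Let $E_X,E_Y$ be the corresponding spectral projectors. Their images are spanned by the planar diagrams $v$ and $w$ which join the points by arcs of color $2$ according to $(12)(34)$ and $(23)(14)$. Each projector is $\delta^{-1}$ times the cup-cap diagram on the two enclosed points. Thus $E_Xw=\delta^{-1}v$ and $E_Yv=\delta^{-1}w$, so that
\[
\operatorname{tr}(E_XE_Y)=\delta^{-2}>1 .
\]
If $X$ and $Y$ generated a finite subgroup of $PGL(W_0)$, they would be scalar multiples of unitary operators for some inner product. Then $E_X,E_Y$ would be orthogonal projectors of rank one, and this trace would be at most $1$.
\end{proof}

\begin{prop}\label{rep}
There is a finite dimensional linear representation $R_r$ of $\Mod(\Sigma_g^1)$ which kills all $T_c^r$ and has infinite image on the fundamental group of every $\pi_1$-injective pair of pants in $\Sigma_g$. For even $r$ it also kills $T_c^{r/2}$ when $c$ is separating.
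\end{prop}

\begin{proof}
Embed $PGL(W)$ in $GL(\operatorname{End}W)$ and let $\mathcal A$ be the linear span of $\rho(\Pi)$. Since $\Pi$ is normal, $\Mod(\Sigma_g^1)$ acts on $\mathcal A$ by conjugation. Let $R_r$ be this action.

For $x\in\Pi$, the loop $T_c^r(x)$ is obtained from $x$ by inserting conjugates of $c^{\pm r}$. By Lemma \ref{order} it has the same image under $\rho$ as $x$. Hence $R_r(T_c^r)=1$. The last assertion also follows from that lemma.

If $R_r(\pi_1(P))$ were finite, the center of $\rho(\pi_1(P))$ would have finite index. By Schur's theorem its commutator subgroup would be finite. As $\rho(\pi_1(P))$ is generated by two elements of finite order, it would itself be finite, contrary to Lemma \ref{pants}.
\end{proof}

\section{Bogomolov--Katzarkov surfaces}

\subsection{The setting}\label{setting}
Let $f:S\to C$ be a nodal fibration with smooth fiber $F$, and put $S^\circ=S\setminus f^{-1}(B)$. The orbifold fundamental group $\Gamma$ is the quotient of $\pi_1(S^\circ)$ by the $N_b$-th powers of the meridians of the components of $f^{-1}(b)$, for $b\in B$. The surface $\widetilde S=\widetilde S[\bN]$ is the normal branched covering of $S$ with group $\Gamma$.

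A vanishing cycle $v$ at a node of $f^{-1}(b)$ is the quotient of two commuting meridians. Hence
\begin{equation}\label{van}
v^{N_b}=1\quad\text{in }\Gamma .
\end{equation}
Conjugation on $\Pi=\pi_1(F)$ defines a homomorphism $\pi_1(S^\circ)\to\Mod(\Sigma_g^1)$. By the Picard--Lefschetz formula, it sends a meridian over $b$ to the product of the twists about the vanishing cycles of $f^{-1}(b)$.

The surface $S(N)$ of \cite{EF} underlies a finite \'etale covering of our orbifold. If the orbifold is uniformizable, the universal covering of $S(N)$ is $\widetilde S[N]$. In general it is the quotient of $\widetilde S[N]$ by a group generated by isotropy elements which die in all finite quotients of $\Gamma$. Such elements die in all linear representations and in $\pi_1(S)$, so the proofs below apply unchanged to this quotient.

We need two known results.

\smallskip
\noindent(A) \cite[Theorem 1]{EKPR} If $X$ is smooth and projective and $R$ is a finite dimensional complex representation of $\pi_1(X)$, then some normal subgroup contained in $\ker R$ defines a holomorphically convex covering of $X$.

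\smallskip
\noindent(B) \cite{LB} Let $Y'\to Y$ be a holomorphic map of normal spaces, with $Y$ Stein. If $Y$ is covered by open sets whose preimages are disjoint unions of finite branched coverings, then $Y'$ is Stein.

\subsection{Proof of Theorem \ref{convex}}
Take $r=N$, except in the compact type case with $N\in\{4,6\}$, where we take $r=2N$. By Proposition \ref{rep}, the pull-back of $R_r$ to $\pi_1(S^\circ)$ factors through $\Gamma$.

The group $\Gamma$ also surjects onto the orbifold fundamental group of $(C,\bN)$. Since $f$ is not isotrivial, either $C$ has positive genus or $|B|\ge3$. So this group is $\Z^2$ or a cocompact Fuchsian group. Let $R$ be the sum of $R_r$ and a faithful linear representation of it.

Let $S\to S^*$ be the contraction onto the stable model. Near a point of $S^*$, the complement of the fibers over $B$ has abelian fundamental group, generated by at most a meridian and a vanishing cycle. By \eqref{van} its image in $\Gamma$ is finite. The $\Gamma$-covering of $S^\circ$ therefore extends to a normal branched covering $\widetilde S^*\to S^*$, and the map $\widetilde S\to\widetilde S^*$ is proper. It is an isomorphism when the fibers are stable. So it suffices to prove that $\widetilde S^*$ is Stein.

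By Selberg's lemma there is a normal subgroup $\Gamma'\subset\Gamma$ of finite index such that $R(\Gamma')$ is torsion-free. The surface $S'=\widetilde S^*/\Gamma'$ is projective with cyclic quotient singularities. The group $\Gamma'$ surjects onto $\pi_1(S')$. Since $R$ kills the point stabilizers in $\Gamma'$, it descends to $\pi_1(S')$.

We claim that $R$ has infinite image on the fundamental group of the normalization of every irreducible curve $Z'\subset S'$. If $Z'$ dominates $C$, this group maps onto a subgroup of finite index in the orbifold group of the base. Otherwise $Z'$ covers a component $Z$ of a stable fiber, possibly a smooth one. The complement of the nodes in $Z$ contains a pair of pants which moves to a $\pi_1$-injective pair of pants $P$ in a nearby smooth fiber. The loops in a subgroup of finite index of $\pi_1(P)$ lift to $S'$, where they can be pushed into the smooth part of $Z'$. Proposition \ref{rep} now gives the claim.

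A resolution of $S'$ has the same fundamental group as $S'$. Applying (A) to it, we obtain a holomorphically convex unramified covering $Y\to S'$ on which $R$ is trivial. By the claim, $Y$ contains no compact curve, so it is Stein. Finally, $Y$ is the quotient of $\widetilde S^*$ by a subgroup of $\Gamma'$ acting properly discontinuously. By (B), $\widetilde S^*$ is Stein. \qed

\section{The Shafarevich conjecture for small exponents}

\subsection{Monodromy of linear systems}
We use Nori's lemma \cite[Lemma 1.5]{No} in the following form. Let $U\to T$ be a smooth morphism of smooth connected varieties, with connected general fiber $U_t$, whose image has complement of codimension at least two. Then the sequence $\pi_1(U_t)\to\pi_1(U)\to\pi_1(T)\to1$ is exact. The idea of the next lemma goes back to \cite{DL}.

\begin{lem}\label{arcs}
Let $D$ be a reduced divisor of degree $e\ge2g(E)+3$ on a smooth projective curve $E$. The monodromy of the reduced members of $|D|$ is transitive on the isotopy classes of embedded arcs in $E\setminus D$ joining two distinct points of $D$.
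\end{lem}

\begin{proof}
Let $U\subset\operatorname{Sym}^eE$ be the locus of reduced divisors. The braid group $\pi_1(U)$ is transitive on these arcs. Let $\mathcal B$ be the kernel of
\[
\pi_1(U)\to\pi_1(\operatorname{Pic}^eE)=H_1(E;\Z).
\]
The stabilizer of an arc surjects onto $H_1(E;\Z)$, as one sees by moving a third point. So $\mathcal B$ is transitive too.

By Nori's lemma, $\mathcal B$ is the image of the fundamental group of a general fiber of $U\to\operatorname{Pic}^eE$. A general line in $|D|$ is transverse to the discriminant in $\operatorname{Sym}^eE$. It can therefore be moved, through transverse lines, into a general fiber of the projective bundle $\operatorname{Sym}^eE\to\operatorname{Pic}^eE$. By Zariski's theorem its loops generate $\mathcal B$.
\end{proof}

Let $X$ be a smooth projective surface, $\mathcal H$ a sufficiently high power of an ample line bundle, and $L=\mathcal H^{\otimes2}$. The discriminant $\Delta\subset|L|$ is an irreducible hypersurface, and by biduality it is not a cone. Let $F$ be a smooth member and let $M$ be the monodromy group of $|L|\setminus\Delta$. The vanishing cycles form a single $M$-orbit of simple closed curves on $F$.

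Let $Q$ be the quotient of $\pi_1(F)$ by the squares of all vanishing cycles. For a vanishing cycle $v$, let $Q_v$ be its normal closure in $Q$.

\begin{prop}\label{commute}
If $v$ and $w$ vanish at two distinct nodes of a nodal member of $|L|$, then $[Q_v,Q_w]=1$.
\end{prop}

\begin{proof}
Nodal members with two marked nodes form a Zariski open subset of a projective bundle over the complement of the diagonal in $X\times X$. This set is connected, so all the pairs $(v,w)$ in question lie in one $M$-orbit. It suffices to treat one of them.

Let $E=\{h=0\}$ be a smooth member of $|\mathcal H|$. In the total space of $\mathcal H$, with tautological section $u$, consider the curves
\[
F_{\epsilon,q}=\{h=\epsilon u,\ u^2=q\},\qquad \epsilon\in\C,\quad q\in H^0(X,L).
\]
For $\epsilon\neq0$ this is the member $h^2=\epsilon^2q$ of $|L|$. For $\epsilon=0$ it is the double covering of $E$ branched at the zeros of $q$. Loops of smooth curves in this family can be pushed off $\{\epsilon=0\}$, so their monodromy belongs to $M$.

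Choose $q_0$ singular at two points of $E$, such that $q_0|_E$ has double zeros there and simple zeros elsewhere. For small $\epsilon$, the curve $F_{\epsilon,q_0}$ has exactly two nodes. Take $F=F_{0,q}$ with $q$ general and close to $q_0$, and call its branch points $b_1,b_2,\dots$. The two vanishing cycles $v,w$ are the preimages of short arcs from $b_1$ to $b_2$ and from $b_3$ to $b_4$. The restriction $H^0(X,L)\to H^0(E,L)$ is onto. By Lemma \ref{arcs}, the preimage of \emph{every} embedded arc between two distinct branch points is therefore a vanishing cycle.

Let $O$ be the orbifold fundamental group of $E$ with points of order two at the $b_i$. It contains $\pi_1(F)$ with index two. An embedded arc determines two involutions $\sigma,\sigma'$, the meridians of its ends, and its preimage represents $\sigma\sigma'$. Since $\sigma$ inverts $\sigma\sigma'$, the element $(\sigma\sigma')^2=[\sigma,\sigma']$ has the same normal closure in $O$ as in $\pi_1(F)$. Let $\overline O$ be the quotient of $O$ by all these elements. Then the image of $\pi_1(F)$ in $\overline O$ surjects onto $Q$.

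Let $O_i\subset\overline O$ be the normal closure of a meridian of $b_i$. We claim that $[O_i,O_j]=1$ for $i\ne j$. Base the group near $b_i$ and let $\sigma$ be the meridian there. For a generic immersed arc $\beta:[0,1]\to E$ from $b_i$ to $b_j$, let $\sigma_\beta$ be the meridian of $b_j$ reached along $\beta$. We show that $\sigma_\beta$ commutes with $\sigma$, by induction on the number of double points.

For embedded arcs this is a defining relation. Otherwise take a double point $\beta(t_1)=\beta(t_2)$, with $t_1<t_2$ and $t_2$ maximal. Push the strand at time $t_1$ along $\beta[t_2,1]$ and across $b_j$, and call the new arc $\beta'$. Let $\beta''$ be $\beta[0,t_1]$ followed by $\beta[t_2,1]$. Both arcs have fewer double points than $\beta$, and
\[
\sigma_\beta=\sigma_{\beta''}\,\sigma_{\beta'}\,\sigma_{\beta''}^{-1}.
\]
This proves the claim. Since $v\in O_1O_2$ and $w\in O_3O_4$, the proposition follows.
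\end{proof}

\subsection{Proof of Theorem \ref{counter}(1)}
By \cite[Theorem 1.1]{OAI}, there is a smooth projective surface $X$ containing a connected nodal curve $Z$, with smooth rational components $Z_i$, such that $\pi_1(Z)\to\pi_1(X)$ has infinite image. Take $L$ as above and a general member $D\in|L-Z|$. For $L$ positive enough, $Z+D$ is a stable curve.

Let $\ell$ be a general line of $|L|$ through $Z+D$. Blowing up the base points of this pencil gives a nodal fibration $S\to\ell$. Its other singular fibers have one node. They are irreducible, hence stable, because the vanishing cycles found in the preceding proof are nonseparating.

Since $\Delta$ is irreducible and is not a cone, Nori's lemma applies to the projection of $|L|\setminus\Delta$ from the point $Z+D$. The target is a projective space, so the monodromy group of the pencil is all of $M$.

The kernel of $\pi_1(F)\to\Gamma$ is invariant under monodromy. By \eqref{van}, it therefore contains $v^{N_b}$ for every vanishing cycle $v$ and every $b$. If $\gcd N_b\le2$, the map $\pi_1(F)\to\Gamma$ thus factors through $Q$.

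Removing the nodes of $Z+D$ from $Z_i$ leaves a planar surface, which we view inside $F$. Its fundamental group is generated by one vanishing cycle for each of these nodes. By Proposition \ref{commute}, these generators commute in $Q$, and their squares are trivial. The stabilizer in $\Gamma$ of an irreducible curve of $\widetilde S$ above $Z_i$ is generated by them and by a central meridian. It is therefore finite. So every irreducible curve of $\widetilde S$ above $Z$ is compact.

On the other hand, $\Gamma$ surjects onto $\pi_1(S)=\pi_1(X)$, so $\widetilde S$ maps to the universal covering $\widetilde X$. A connected component $\widetilde Z$ of the preimage of $Z$ in $\widetilde S$ maps onto a connected component of the preimage of $Z$ in $\widetilde X$. The latter is noncompact. Hence $\widetilde Z$ is closed and noncompact, while every holomorphic function is constant on it. Thus $\widetilde S$ is not holomorphically convex. \qed

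\subsection{End of proof of Theorem \ref{counter}}
Let $g\ge4$. In the coarse space $\overline M_g$, the curves with automorphisms form the divisor $\Delta_1$ of elliptic tails together with a locus of codimension at least two. Let $C_0\subset\overline M_g$ be a general complete intersection curve. Take a double covering $C\to C_0$ branched at $C_0\cap\Delta_1$ and at a nonempty set of points of $C_0\cap M_g$.

The curve $C$ lifts to the moduli stack and meets every boundary divisor transversally. We obtain a nodal fibration with stable fibers. Its monodromy group is $\Mod(\Sigma_g)$, by the Lefschetz theorem and because the double covering is ramified over $C_0\cap M_g$.

For $N=3$, relation \eqref{van} now shows that every nonseparating simple loop has trivial cube in $\Gamma$. The fundamental group of a punctured elliptic tail thus maps to $\Gamma$ through
\[
\langle a,b\mid a^3,\ b^3,\ (ab)^3,\ (ab^{-1})^3\rangle ,
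\]
which has order $27$. The irreducible curves of $\widetilde S[3]$ above this tail are compact, so $\widetilde S[3]$ is not Stein. \qed

\subsection{Concluding remarks}
The proof of Theorem \ref{convex} uses only the conclusion of Proposition \ref{rep}. To treat $N=4$ or $N=6$ in genus $g$, it would suffice to find a linear representation of $\Mod(\Sigma_g^1)$ which kills the $N$-th powers of twists and is infinite on all pairs of pants. We do not know whether one exists for large $g$.

The constant in Theorem \ref{unif}(2) is effective but very large. We do not know whether $\Mb[\bk]$ is uniformizable as soon as all the $k_c$ are large, with no divisibility condition.

\end{document}
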